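\documentclass[oneside,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem*{assump*}{Assumptions}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\title[A symmetry result for non-planar Ising ferromagnets]{A symmetry result in two dimensions for Gibbs states of non-planar Ising ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

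\begin{document}

\begin{abstract}
We study the Ising energy
\[
\mathcal E(\sigma,\La)=-\sum_{\{x,y\}\cap\La\neq\emptyset}J_{xy}\,\sigma_x\sigma_y
\]
for an arbitrary doubly periodic, connected, ferromagnetic interaction of finite range in two dimensions. We show that at every non-critical temperature each Gibbs state is a convex combination of the plus and minus states. This removes the planarity assumption from the Aizenman--Higuchi theorem throughout the ordered phase, and covers finite-range models on $\Z^2$ and slabs of any thickness.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the set of equilibrium states of a two-dimensional ferromagnet whose bonds may cross. Let $V\subset\R^2$ be a periodic set of points and let $J_{xy}\geq0$ be periodic couplings of finite range. For $\sigma\in\{-1,1\}^V$ and a finite set $\La\subset V$, put
\begin{equation}\label{energy}
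\mathcal E(\sigma,\La):=-\sum_{\{x,y\}\cap\La\neq\emptyset}J_{xy}\,\sigma_x\sigma_y .
\end{equation}
Given $\beta\geq 0$ and an exterior datum $\eta$, let $\mu_\La^\eta$ be the probability measure proportional to $e^{-\beta\mathcal E(\sigma,\La)}$ on the configurations equal to $\eta$ outside $\La$. A \emph{Gibbs state} is a probability measure $\mu$ such that
\[
\mu=\int\mu_\La^\eta\,d\mu(\eta)\qquad\text{for every finite }\La .
\]
The data $\eta\equiv\pm1$ give, as $\La\uparrow V$, two periodic Gibbs states $\mu^\pm$. The question is whether there are other extremal states, such as a state with an interface between the two phases.

For the nearest-neighbour model on $\Z^2$ there are none. This is the theorem of Aizenman \cite{Aiz80} and Higuchi \cite{Hig81}, which builds on the work of Russo \cite{Rus79}. Georgii and Higuchi \cite{GH00} simplified the proof and extended it to other planar lattices, and Coquille and Velenik \cite{CV12} gave a quantitative version. The planar Potts model is treated in \cite{CDIV14,GM23}. All these arguments rely on planarity, through duality or through the fact that paths of opposite spins cannot cross. In dimension three the conclusion is false at low temperature \cite{Dob72}.

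One expects the dimension alone to decide the matter, since an interface in the plane is a one-dimensional object and should fluctuate. Much less is known without planarity, however. The result of Dobrushin and Shlosman \cite{DS85} concerns very low temperatures. For general temperatures, Lebowitz \cite{Leb77}, Bodineau \cite{Bod06} and finally Raoufi \cite{Rao20} classified the states that are \emph{assumed} to be translation invariant. The particular states produced by a flat $\pm$ exterior datum can be handled by shifting that datum, see \cite{BLP79} and, for long-range couplings, \cite{CELR18}. To our knowledge, the classification of all Gibbs states in the whole ordered phase was open even for the square lattice with nearest and next-nearest neighbour couplings, and for slabs. We prove it here for every periodic, connected, finite-range ferromagnet in two dimensions.

The idea comes from the calculus of variations. Bucur \cite{Buc20} proves that global minimizers of a general nonlocal phase-transition energy in $\R^2$ are one-dimensional, by a method that goes back to \cite{SV13,BV16}. She compares a minimizer with a competitor that is a translate of it in a large ball and is unchanged far away. A bound on the growth of the energy makes the cost of this competitor small in dimension two, and a comparison principle turns the small cost into symmetry. Nothing in this scheme requires the interaction to be local or planar. For particles in the continuum, deformations of the same kind are classical in statistical mechanics \cite{FP81,Ric07}.

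On a lattice there is no smooth interpolation between a translation and the identity, so the second-order cancellation of \cite{Buc20} is not available. We translate the inside of a square abruptly and repair the interfaces where they cross its boundary. In a box of size $N$ the interfaces have total length $O(N)$, so they cross a well-chosen square at $O(1)$ places, and the repair has bounded cost. At positive temperature a bounded cost is enough, because distinct extremal Gibbs states are mutually singular.

To carry this out we need exponential mixing and local uniqueness for the random-cluster representation. On $\Z^d$ with $d\geq3$ these are due to Bodineau \cite{Bod05} and to Duminil-Copin, Goswami and Raoufi \cite{DGR20}, with simpler proofs in \cite{Sev24,GPPS26}. The available two-dimensional proofs use planarity (see the discussions in \cite{GPPS26,GKPPS26}), so we prove the estimates that we need.

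Section \ref{sec:main} states the assumptions and the main result. Section \ref{sec:repr} recalls the random-cluster representation and the comparison principles. Section \ref{sec:mix} contains the mixing estimates and Section \ref{sec:energy} the energy estimates. The main result is proved in Section \ref{sec:proof} and applied to two families of models in Section \ref{sec:ex}. Some classical tools are collected in the Appendix.

\section{Main result and assumptions on $J$}\label{sec:main}

Let $V\subset\R^2$ be non-empty and locally finite. To each pair $\{x,y\}$ of distinct points of $V$ we attach a number $J_{xy}$, and we let $E$ be the set of pairs with $J_{xy}\neq0$.

\begin{assump*}
Throughout the paper we require:
\begin{itemize}
\item ferromagnetism
\begin{equation}\label{ferro} J_{xy}\geq0,\end{equation}
\item periodicity
\begin{equation}\label{per} V+z=V,\qquad J_{x+z,y+z}=J_{xy}\qquad\text{for all }z\in\Z^2,\end{equation}
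\item finite range
\begin{equation}\label{range} \sup_{\{x,y\}\in E}|x-y|<\infty,\end{equation}
\item irreducibility
\begin{equation}\label{conn} \text{the graph $(V,E)$ is connected.}\end{equation}
\end{itemize}
\end{assump*}

By the Griffiths inequalities and \eqref{conn}, the magnetization $\mu^+(\sigma_x)$ is non-decreasing in $\beta$, and it is positive either for all $x$ or for none. We set
\[
\beta_c:=\inf\{\beta\geq0:\ \mu^+(\sigma_x)>0\}.
\]

\begin{thm}\label{main}
Assume \eqref{ferro} to \eqref{conn} and let $\beta\neq\beta_c$. Then the Gibbs states of the energy \eqref{energy} are exactly the measures
\[
\alpha\mu^++(1-\alpha)\mu^-,\qquad \alpha\in[0,1].
\]
In particular, all of them are invariant under the translations of $\Z^2$.
\end{thm}

No invariance under reflections or rotations is assumed. At $\beta=\beta_c$ the conclusion holds whenever the critical magnetization vanishes, since the Gibbs state is then unique. Continuity of the phase transition is a separate problem, which we do not address.

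\section{Representation and comparison of Gibbs states}\label{sec:repr}

Distances and diameters refer to the supremum norm $|\cdot|$. We identify each edge with a closed segment, so paths are polygonal curves, possibly with crossings. After translating $V$ we may suppose that no edge contains a point of $\Z^2$. Let $\La_n(z):=z+[-n,n]^2$, and let $E_n(z)$ be the set of edges contained in $\La_n(z)$. We omit $z$ when $z=0$. Two points of a lattice $s\Z^2$, called \emph{sites}, are \emph{adjacent} if their distance is $s$. Thus each site has eight neighbours.

By \eqref{per}, \eqref{range} and \eqref{conn}, there is an integer $\rho\geq1$ with the following properties: every edge has length at most $\rho$, and any two vertices are joined by a path that stays within distance $\rho$ of the segment between them. The positive constants $c,C$ may change from line to line. They depend only on $V$, $J$ and $\beta$, unless stated otherwise. We write $\sigma_A:=\prod_{x\in A}\sigma_x$, in particular when $A$ is an edge.

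The following facts are classical, see \cite[Chapters 3 and 6]{FV17} and \cite[Chapter 7]{Geo11}. The second one is our comparison principle.

\begin{prop}\label{compare}
\emph{a)} If $\mu^+(\sigma_x)=0$ for all $x$, there is only one Gibbs state.

\emph{b)} Every Gibbs state is a mixture of extremal ones, and distinct extremal Gibbs states are mutually singular. Hence two extremal states coincide if, for some $c>0$ and arbitrarily large $N$, their restrictions to $\La_N$ are at total variation distance at most $1-c$.
\end{prop}

For a finite set $H\subset E$, let $V_H$ be the set of its endpoints and let $\partial H$ be the set of those that also belong to an edge of $E\setminus H$. A \emph{boundary condition} $\xi$ is a partition of $\partial H$. With $p_e:=1-e^{-2\beta J_e}$, the random-cluster measure on $\{0,1\}^H$ is
\[
\phi_H^\xi(\omega)\ \propto\ 2^{k^\xi(\omega)}\prod_{e\in H}p_e^{\omega_e}(1-p_e)^{1-\omega_e}.
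\]
Here $\omega$ is identified with its set of open edges, and $k^\xi(\omega)$ counts its clusters after each block of $\xi$ has been contracted. The free and wired conditions are denoted by $0$ and $1$. We add the inverse temperature as a subscript when needed.

We use the standard properties of these measures, which hold on any finite graph \cite[Chapters 1--3]{Gri06}: the FKG inequality, the domain Markov property, and monotonicity in $\xi$ and $\beta$. Given all other edges, $e$ is open with probability $p_e$ if its endpoints are already connected, and $p_e/(2-p_e)$ otherwise. We refer to the resulting uniform bounds as \emph{finite energy}.

We also use the Edwards--Sokal coupling. Write $\mu_H^\eta:=\mu^\eta_{V_H\setminus\partial H}$, and let $D_\eta$ be the event that no open path joins two vertices of $\partial H$ with different values of $\eta$. To sample $\mu_H^\eta$, take $\omega$ with law $\phi_H^1(\cdot\mid D_\eta)$. Give each cluster meeting $\partial H$ the sign prescribed by $\eta$, and give independent uniform signs to the other clusters. In this coupling
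\begin{equation}\label{ES}
\phi^1_H(\omega_e=1\mid D_\eta)=\frac{p_e}2\big(1+\mu_H^\eta(\sigma_e)\big).
\end{equation}
The same relation holds between the free measures, for which all clusters receive independent signs.

Finally, we record the usual sprinkling argument. The symbol $\preceq$ denotes stochastic domination.

\begin{lem}\label{sprinkle}
For $0<\beta'<\beta$ there is $\varepsilon>0$, independent of $H$, with the following property. If $\omega'\sim\phi^0_{H,\beta'}$, $\omega\sim\phi^0_{H,\beta}$, and $\gamma$ is an independent Bernoulli percolation of parameter $\varepsilon$, then
\[
\omega'\cup\gamma\preceq\omega\qquad\text{and}\qquad\omega'\preceq\omega\setminus\gamma .
\]
\end{lem}

\begin{proof}
Choose $\varepsilon$ so that both $p_e$ and $p_e/(2-p_e)$ increase by at least $\varepsilon$ from $\beta'$ to $\beta$, for every $e$. Reveal the edges one at a time. If $\omega'\leq\omega$ on the edges already revealed, monotonicity shows that the conditional probabilities $a'$ and $a$ of opening the next edge satisfy $a'+\varepsilon\leq a$. Hence $a'+\varepsilon(1-a')\leq a$ and $a'\leq a(1-\varepsilon)$, so either coupling can be continued.
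\end{proof}

\section{Preliminary mixing estimates}\label{sec:mix}

From now on $\beta>\beta_c$. The goal of this section is Theorem \ref{mixing}, which is the only result of the section used later.

Given signs $\theta_e=\pm1$ on the edges, a cycle is \emph{frustrated} if the product of its signs is $-1$. Our first lemma adapts the proof by Lebowitz and Pfister \cite{LP81} that the surface tension is positive.

\begin{lem}\label{frust}
If $E_n$ contains $q$ edge-disjoint frustrated cycles, then
\[
\phi^0_{E_n}(\text{no open cycle is frustrated})\leq e^{Cn-cq}.
\]
\end{lem}

\begin{proof}
Let $Z$ and $Z_\theta$ be the free Ising partition functions on $E_n$ with couplings $J_e$ and $\theta_eJ_e$. Expand
\[
e^{\beta J_e\theta_e\sigma_e}=e^{\beta J_e}\big(1-p_e+p_e\one\{\sigma_e=\theta_e\}\big).
\]
The equations $\sigma_e=\theta_e$, $e\in\omega$, have $2^{k^0(\omega)}$ solutions if $\omega$ has no frustrated cycle, and none otherwise. So the probability in the statement equals $Z_\theta/Z$. Since $|\partial E_n|\leq Cn$, it is at most $e^{Cn}Z_\theta^+/Z^+$, where the superscript means that the spins on $\partial E_n$ are fixed to $+1$.

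Fix $\beta'\in(\beta_c,\beta)$ and let $m>0$ be the minimum of $\mu^+(\sigma_x)$ at $\beta'$. For $b\in[\beta',\beta]$, denote by $\av\cdot$ and $\av\cdot'$ the expectations associated with $Z^+$ and $Z^+_\theta$ at inverse temperature $b$. Then
\[
\frac{d}{db}\log\frac{Z^+}{Z^+_\theta}=\sum_{e\in E_n}J_e\big(\av{\sigma_e}-\theta_e\av{\sigma_e}'\big),
\]
and each term is non-negative by Proposition \ref{ginibre}.

Take a frustrated cycle and a vertex $o$ on it. By the Griffiths inequalities $\av{\sigma_o\sigma_x}\geq m^2$. Set $f(x):=\av{\sigma_o\sigma_x}'/\av{\sigma_o\sigma_x}$. For $e=\{x,y\}$, Proposition \ref{ginibre} with $\sigma_A=\sigma_o\sigma_x$ and $\sigma_B=\sigma_o\sigma_y$ gives
\[
\av{\sigma_e}-\theta_e\av{\sigma_e}'\geq m^4\,|f(y)-\theta_ef(x)|.
\]
Since $f(o)=1$ and the product of the signs is $-1$, the right-hand sides add up to at least $2m^4$ along the cycle. Thus the derivative is at least $cq$. As $Z_\theta^+\leq Z^+$ at $\beta'$, integration over $[\beta',\beta]$ concludes the proof.
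\end{proof}

For integers $s,M\geq 2$ and $z\in\Z^2$, a \emph{circuit around $z$} is a cycle in $\La_{Ms}(z)\setminus\La_s(z)$ whose winding number about $z$ is odd. Let $\mathrm{Circ}_s(z)$ be the event that, for every set $F$ of at most $s$ edges, $\omega\setminus F$ contains a circuit around $z$.

\begin{lem}\label{circ}
There is $M$ such that $\phi^0_{E_{Ms}}(\mathrm{Circ}_s(0))\to1$ as $s\to\infty$.
\end{lem}

\begin{proof}
Fix $\beta'\in(\beta_c,\beta)$. Let $T_z$ be the decreasing event that no open cycle has odd winding number about $z$. For integers $j,\ell$, put
\[
S:=3\ell\Z^2\cap\La_{3j\ell},\qquad n:=(3j+1)\ell .
\]
From each point of $S$ draw a ray that avoids $V$, and let $\theta_e=-1$ if $e$ crosses an odd number of these rays. A cycle is then frustrated exactly when the sum of its winding numbers about the points of $S$ is odd.

For large $\ell$, each box $\La_\ell(z)$, $z\in S$, contains $c\ell$ disjoint frustrated cycles. Indeed, closed walks following the squares of radii $5\rho,10\rho,\dots$ about $z$ wind once, and each contains a cycle of odd winding number. By the FKG inequality and Lemma \ref{frust},
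\[
\prod_{z\in S}\phi^0_{E_n,\beta'}(T_z)\leq\phi^0_{E_n,\beta'}\Big(\bigcap_{z\in S}T_z\Big)\leq \exp\big(C(3j+1)\ell-c(2j+1)^2\ell\big).
\]
Fix $j$ so large that the second term in the exponent is at least twice the first. Then one of the $(2j+1)^2$ factors is at most $e^{-c\ell}$. Since $E_n\subset E_{2n}(z)$, monotonicity in the domain and periodicity give $\phi^0_{E_n,\beta'}(T_0)\leq e^{-cn}$ for all large $n$.

By Lemma \ref{sprinkle}, for $\kappa>0$,
\[
\varepsilon^{\kappa n}\,\phi^0_{E_n,\beta}\big(\omega\setminus F\in T_0\text{ for some $F$ with }|F|\leq\kappa n\big)\leq\phi^0_{E_n,\beta'}(T_0)\leq e^{-cn}.
\]
We fix $\kappa$ so small that the probability on the left tends to zero.

The connected set $Y:=\partial\La_s\cup([0,s]\times\{0\})$ meets at most $Cs$ edges. A cycle that avoids $Y$ and winds an odd number of times about $0$ does the same about $\partial\La_s$, so it lies outside $\La_s$. It suffices to take $n=Ms$ with $\kappa M\geq C+1$.
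\end{proof}

Two circuits may cross without being connected. We join them by sprinkling, with a union bound over bipartitions of clusters as in \cite{BT17,Sev24}.

Fix $\beta'\in(\beta_c,\beta)$ and let $M$ be given by Lemma \ref{circ} at $\beta'$. Let $\gamma$ be an independent Bernoulli percolation of parameter $\varepsilon/2$, with $\varepsilon$ from Lemma \ref{sprinkle}. A \emph{piece at $z$} is a cluster of $\omega\cap E_{4Ms}(z)$ of diameter at least $s$. A \emph{contact} is a pair of edges that belong to different pieces and intersect as segments. Let $F_z$ be the set of edges that take part in a contact whose two pieces are not connected in $(\omega\cup\gamma)\cap E_{5Ms}(z)$. We call $z$ \emph{solid} if
\[
\omega\in\mathrm{Circ}_s(z)\qquad\text{and}\qquad|F_z|\leq s .
\]

\begin{lem}\label{solid}
\emph{a)} If $\omega\sim\phi^\xi_{E_{5Ms},\beta'}$, the probability that $0$ is solid tends to $1$ as $s\to\infty$, uniformly in $\xi$.

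\emph{b)} If $z_0,\dots,z_j$ is a path of solid sites of $s\Z^2$, then $\omega\cup\gamma$ contains a path from $\La_{2Ms}(z_0)$ to $\La_{2Ms}(z_j)$ inside $\bigcup_iE_{5Ms}(z_i)$.
\end{lem}

\begin{proof}
a) We first show that the number $P$ of pieces satisfies $\mathbb EP=o(s)$, for any choice of $\xi=\xi(s)$. Average the law of $\omega$ over the translations by the points of $\Z^2\cap\La_{4Ms}$. It is enough to work along a subsequence on which these averages converge to a measure $\nu$. This measure is periodic and has finite energy, so it has at most one infinite cluster by Proposition \ref{BK}.

For $\rho\leq j\leq t$, let $B_t$ be the local event that two vertices of $\La_j$ are joined to the complement of $\La_t$, but are not joined to each other in $E_{t+\rho}$. For fixed $j$ we have $\nu(B_t)\to0$ as $t\to\infty$.

Let $s>2t$. Each piece has a vertex in $\La_j(z)$ for at least $cjs$ points $z\in\Z^2\cap\La_{4Ms}$. Each box $\La_j(z)$ contains vertices of at most $Cj^2$ pieces. It contains vertices of at most one piece if $|z|\leq4Ms-t-\rho$ and the translate of $B_t$ to $z$ fails. Double counting gives
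\[
\limsup_{s\to\infty}\frac{\mathbb EP}s\leq\frac Cj+Cj\,\nu(B_t).
\]
Letting $t\to\infty$ and then $j\to\infty$ proves the claim.

Now condition on $\omega$. For each contact, choose a path of bounded length joining its two edges, and call it a bridge. Suppose that $|F_0|>s$. Colouring the clusters of $(\omega\cup\gamma)\cap E_{5Ms}$ at random with two colours, we find a colouring of the pieces with at least $s/4$ bichromatic contacts, none of which has its bridge contained in $\gamma$. For any fixed colouring with that many bichromatic contacts, at least $cs$ of the bridges are pairwise disjoint. Therefore
\[
\mathbb P(|F_0|>s\mid\omega)\leq2^Pe^{-cs},
\]
which tends to zero in probability. Since $\mathrm{Circ}_s(0)$ is increasing, a) follows from Lemma \ref{circ}.

b) For each $i$, choose an open circuit $c_i$ around $z_i$ that avoids $F_{z_i}$. If $c_i$ and $c_l$ intersect as curves, both lie in pieces at $z_i$. By the definition of $F_{z_i}$, they are then connected in $(\omega\cup\gamma)\cap E_{5Ms}(z_i)$.

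Let $\Delta_i$ be the complement of the unbounded component of $\R^2\setminus c_i$. Then $\La_s(z_i)\subset \Delta_i\subset\La_{Ms}(z_i)$. If two of the curves are disjoint, the corresponding sets are either disjoint or strictly nested. For each $i$, choose $i^*$ such that $\Delta_{i^*}$ contains $\Delta_i$ and is maximal for inclusion. The sets $\Delta_{i^*}$ and $\Delta_{(i+1)^*}$ intersect and are not strictly nested, so their curves intersect. Hence all the circuits $c_{i^*}$ are connected to one another. Finally, $z_i\in \Delta_{i^*}$ implies $c_{i^*}\subset\La_{2Ms}(z_i)$.
\end{proof}

Sites congruent modulo $11Ms$ have disjoint boxes $\La_{5Ms}(z)$. By the Markov property and Lemma \ref{solid} a), we can therefore fix $s\geq\rho$ so that the following holds for every $H$. For two independent copies of $(\omega,\gamma)$ with $\omega\sim\phi^0_{H,\beta'}$, and for any set $S\subset s\Z^2$ of sites with $E_{5Ms}(z)\subset H$,
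\begin{equation}\label{sparse}
\mathbb P(\text{no site of $S$ is solid in both copies})\leq\delta_0^{|S|},
\end{equation}
where $\delta_0$ is the constant of Proposition \ref{peierls}.

We turn to correlations. As in \cite{DGR20,GPPS26}, the point is that two long paths of a duplicated system are unlikely to stay disconnected. We use a backbone exploration in the spirit of \cite{Aiz82}.

\begin{prop}\label{four}
Consider the free Ising model on the graph obtained from $E_{3n}$ by adding finitely many edges, with arbitrary positive couplings, between vertices outside $\La_{2n}$. For all vertices $x,y\in\La_n$ and $u,v\notin\La_{2n}$,
\[
\av{\sigma_x\sigma_y;\sigma_u\sigma_v}:=\av{\sigma_x\sigma_y\sigma_u\sigma_v}-\av{\sigma_x\sigma_y}\av{\sigma_u\sigma_v}\leq Ce^{-cn},
\]
where the constants do not depend on the added edges.
\end{prop}

\begin{proof}
We may suppose that $n$ is large and that $S:=\{x,y,u,v\}$ has four elements. Let $K_e$ be the couplings, with $\beta$ included, and let $Z$ be the partition function.

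\smallskip\noindent\textbf{Step 1. Two paths.}
Let $\sigma,\sigma'$ be independent copies and put $\tau:=\sigma\sigma'$. The covariance is the expectation of $\sigma_S(1-\tau_x\tau_y)$. Write
\[
e^{K_e(\sigma_e+\sigma'_e)}=a_e+\sigma_eb_e,
\]
where
\[
a_e:=1+(\cosh2K_e-1)\one\{\tau_e=1\},\qquad b_e:=\sinh(2K_e)\one\{\tau_e=1\}.
\]
Expand the product, multiply by $\sigma_S$, and sum over $\sigma$ with $\tau$ fixed. Up to a power of $2$, this leaves the sum of $\prod_{e\in Y}b_e\prod_{e\notin Y}a_e$ over the edge sets $Y$ whose vertices of odd degree are exactly those of $S$.

We explore $Y$ as follows. Starting from $x$, examine in a fixed order the unexamined edges at the current vertex until an edge of $Y$ is found, and cross it. Stop on reaching another vertex of $S$. Then do the same from one of the two remaining vertices of $S$, chosen by a fixed rule, until the last one is reached. By parity, neither walk gets stuck.

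Let $\Gamma$ be the set of crossed edges and $\bar\Gamma$ the set of examined edges. Every edge of $\bar\Gamma$ has an endpoint on $\Gamma$. The sets $Y$ with a given outcome $(\Gamma,\bar\Gamma)$ are exactly the unions of $\Gamma$ with an even subgraph disjoint from $\bar\Gamma$. Summing over these even subgraphs, we obtain for every function $f$
\[
Z^2\,\mathbb E[\sigma_Sf(\tau)]=\sum_{(\Gamma,\bar\Gamma)}\ \sum_{\sigma,\sigma'}f(\tau)\,w_\Gamma(\sigma,\sigma'),
\]
with
\[
w_\Gamma:=\prod_{e\in\Gamma}b_e\prod_{e\in\bar\Gamma\setminus\Gamma}a_e\prod_{e\notin\bar\Gamma}e^{K_e(\sigma_e+\sigma_e')}\geq0 .
\]
The choice $f=1$ shows that the total mass of these weights is at most $Z^2$. Denoting by $\av\cdot_\Gamma$ the normalized expectation with weight $w_\Gamma$, it is thus enough to prove
\begin{equation}\label{goal}
1-\av{\tau_x\tau_y}_\Gamma\leq Ce^{-cn}\qquad\text{for every outcome.}
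\end{equation}
The left-hand side vanishes if $x$ and $y$ are connected in $\Gamma$. Otherwise their components $\Gamma_x$ and $\Gamma_y$ each contain one of $u,v$. Hence both cross $\La_{2n}\setminus\La_n$ along edges of $E$.

\smallskip\noindent\textbf{Step 2. A random set of constraints.}
The factors $b_e$ impose $\tau_e=1$ on $\Gamma$. The rest of $w_\Gamma$ is proportional to a product of factors of the form $1-p+p\one\{\text{constraint}\}$. For $e\notin\bar\Gamma$ there are two constraints, $\sigma_e=1$ and $\sigma'_e=1$, each with $p=1-e^{-2K_e}$. For $e\in\bar\Gamma\setminus\Gamma$ the constraint is $\tau_e=1$, with $p=1-1/\cosh2K_e$.

Expanding produces a random set of active constraints. Given this set, $(\sigma,\sigma')$ is uniform on the group of solutions, of which $\tau_x\tau_y$ is a character. So $\av{\tau_x\tau_y}_\Gamma$ is the probability of the increasing event that the active constraints, together with those on $\Gamma$, force $\tau_x=\tau_y$.

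Given the others, a constraint is active with probability $p$ if they imply it, and $p/(2-p)$ otherwise. By Proposition \ref{holley}, the active set dominates three independent objects: two free random-cluster configurations on the complement of $\bar\Gamma$, one for $\sigma$ and one for $\sigma'$, and a Bernoulli percolation $\pi$ on $\bar\Gamma\setminus\Gamma$ with parameters $p/(2-p)$.

Put $H:=E_{3n}\setminus\bar\Gamma$. By monotonicity and Lemma \ref{sprinkle}, we may replace the two random-cluster configurations by $\omega\cup\gamma\cup\hat\gamma$ and $\omega'\cup\gamma'\cup\hat\gamma'$. Here $\omega,\omega'\sim\phi^0_{H,\beta'}$, the other four are Bernoulli percolations on $H$ of parameter $\varepsilon/2$, and all are independent.

Call an edge of $E_{3n}$ \emph{tied} if it belongs to $\Gamma\cup\pi\cup(\hat\gamma\cap\hat\gamma')$. Edges are tied independently, with probability at least $c$, and independently of $(\omega,\gamma,\omega',\gamma')$. A tied edge forces $\tau_e=1$. Also, two vertices connected in both copies are forced to have the same value of $\tau$.

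\smallskip\noindent\textbf{Step 3. Joining the paths.}
Consider the sites $z\in s\Z^2$ with $1.2n\leq|z|\leq1.8n$. Say that $z$ is \emph{near} $\Gamma_x$ if $\La_{6Ms}(z)$ contains a vertex of $\Gamma_x$, and similarly for $\Gamma_y$. A site that is near neither has $E_{5Ms}(z)\subset H$. By \eqref{sparse} and Proposition \ref{peierls}, with probability at least $1-Ce^{-cn}$ there are $cn$ disjoint closed paths of sites surrounding the origin, on which every site is near $\Gamma_x$, near $\Gamma_y$, or solid in both copies.

Each closed path is crossed by $\Gamma_x$ and by $\Gamma_y$. So it contains an arc $z_0,\dots,z_j$, with $j\geq0$, such that $z_0$ is near $\Gamma_x$, $z_j$ is near $\Gamma_y$, and the other sites are near neither.

Suppose that all edges of $E_{8Ms}(z_0)\cup E_{8Ms}(z_j)$ are tied. This forces $\tau=\tau_x$ on $\La_{7Ms}(z_0)$ and $\tau=\tau_y$ on $\La_{7Ms}(z_j)$. If $j\leq1$, these boxes share a vertex. If $j\geq2$, the edges of $E_{3Ms}(z_1)$ and $E_{3Ms}(z_{j-1})$ are open in both copies. Lemma \ref{solid} b) then shows that any vertex of $\La_{2Ms}(z_1)$ is connected to any vertex of $\La_{2Ms}(z_{j-1})$ in both copies. In either case $\tau_x=\tau_y$ is forced.

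Since the arcs are disjoint, we can select $cn$ of them whose sets $E_{8Ms}(z_0)\cup E_{8Ms}(z_j)$ are pairwise disjoint. These sets are entirely tied independently, each with probability at least $c$. This proves \eqref{goal}.
\end{proof}

For $z\in\Z^2$ and $n\geq\rho$, let $\A_n(z)$ be the set of vertices of $\La_{2n}(z)$ that are joined by an open path to the complement of $\La_{4n}(z)$. Let $U_n(z)$ be the event that
\begin{itemize}
\item some vertex of $\La_n(z)$ is joined to the complement of $\La_{5n}(z)$, and
\item $\A_n(z)$ is contained in a single cluster of $\omega\cap E_{6n}(z)$.
\end{itemize}
This event depends only on $E_{6n}(z)$. Suppose that either $n=n'\geq|z-z'|$, or $|z-z'|\leq1$, $|n-n'|\leq1$ and $n\geq5$. Then $\La_n(z)\subset\La_{2n'}(z')$ and $\La_{4n'}(z')\subset\La_{5n}(z)$, so
\begin{equation}\label{chain}
\A_n(z)\cap\A_{n'}(z')\neq\emptyset\qquad\text{on }U_n(z).
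\end{equation}

\begin{thm}\label{mixing}
As $H\uparrow E$, the measures $\phi_H^\xi$ converge to a periodic measure $\phi$ that does not depend on the boundary conditions. Moreover, for every $\xi$:

\emph{a)} if $B\subset H$, the total variation distance between the restrictions of $\phi_H^\xi$ and $\phi$ to $B$ is at most
\[
C\sum_{e\in B}e^{-c\dist(e,E\setminus H)};
\]

\emph{b)} $\phi^\xi_{E_{6n}(z)}(U_n(z))\geq1-Ce^{-cn}$.
\end{thm}

\begin{proof}
Adding an edge $f$ with coupling $K>0$ to a ferromagnet increases $\av{\sigma_e}$ by
\[
\frac{\tanh K\,\av{\sigma_e;\sigma_f}}{1+\tanh K\,\av{\sigma_f}}\leq\av{\sigma_e;\sigma_f}.
\]
We can wire $\partial E_{3n}$ by adding at most $Cn$ edges and sending their couplings to infinity. For $e\in E_n$, Proposition \ref{four} and \eqref{ES} therefore give
\[
\phi^1_{E_{3n}}(\omega_e)-\phi^0_{E_{3n}}(\omega_e)\leq Cne^{-cn}.
\]
By monotonicity and periodicity,
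\[
\phi^1_H(\omega_e)-\phi^0_H(\omega_e)\leq Ce^{-c\dist(e,E\setminus H)}\qquad\text{for all }e\in H.
\]
Any measure between $\phi_H^0$ and $\phi_H^1$ has a monotone coupling with $\phi^0_H$, in which this quantity bounds the probability of disagreement at $e$. This gives the convergence and a).

For b), take $z=0$ and first $\xi=0$. The first condition in $U_n(0)$ holds with probability at least $1-Ce^{-cn}$. This follows from Lemmas \ref{sprinkle} and \ref{solid} b), with \eqref{sparse} and Proposition \ref{peierls} applied in the annulus $n/2\leq|z|\leq11n/2$. For the second condition, the Edwards--Sokal coupling and the FKG inequality give
\[
\av{\sigma_x\sigma_y\sigma_u\sigma_v}\geq\av{\sigma_x\sigma_y}\av{\sigma_u\sigma_v}+\phi^0_{E_{6n}}(x\leftrightarrow u,\ y\leftrightarrow v,\ x\nleftrightarrow y).
\]
We apply Proposition \ref{four} and sum over the at most $Cn^8$ choices of $x,y\in\La_{2n}$ and $u,v\notin\La_{4n}$.

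For general $\xi$, couple $\omega^0\leq\omega^\xi$. They agree on $E_{5n}$ with probability at least $1-Ce^{-cn}$. In that case they have the same set $\A_n(0)$, and $\omega^0\in U_n(0)$ implies $\omega^\xi\in U_n(0)$.
\end{proof}

\section{Preliminary energy estimates}\label{sec:energy}

The first estimate bounds the interaction across a square, when the prescribed edges come close to it at only a few places. It is a form of ratio mixing, compare \cite{Ale98}. For an integer $r\geq1$, put $R_r:=\Z^2\cap\partial\La_r$.

\begin{lem}\label{ratio}
Let $I\subset E_r\subset H$ with $H$ finite, and set $d(z):=\dist(z,I\cup(E\setminus H))$. Suppose that
\[
\sum_{z\in R_r}(1+d(z))^{-3}\leq K.
\]
Then there is $C_K$, depending only on $K$, $V$, $J$ and $\beta$, such that for all $\xi$ and all $\zeta\in\{0,1\}^I$
\[
C_K^{-1}\,\phi(\omega|_I=\zeta)\leq\phi_H^\xi(\omega|_I=\zeta)\leq C_K\,\phi(\omega|_I=\zeta).
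\]
\end{lem}

\begin{proof}
The restriction of $\phi$ to $H$ is a mixture of the measures $\phi_H^{\xi'}$. So it suffices to compare $P:=\phi_H^\xi$ with $P':=\phi_H^{\xi'}$.

Call $z\in R_r$ \emph{wide} if $d(z)\geq d_0$, where $d_0$ is a large constant depending on $K$. At most $K(1+d_0)^3$ points of $R_r$ are not wide. Put $n(z):=\lfloor d(z)/12\rfloor$ and
\[
B:=\bigcup_{z\text{ wide}}E_{6n(z)}(z),\qquad U:=\bigcap_{z\text{ wide}}U_{n(z)}(z).
\]
The edges of $E_{6n(z)}(z)$ are at distance at least $d(z)/2$ from $I\cup(E\setminus H)$. Also,
\[
\sum_{z\text{ wide}}d(z)^2e^{-cd(z)}\leq K\sup_{d\geq d_0}(1+d)^5e^{-cd}.
\]
We apply Theorem \ref{mixing} in $H\setminus I$. For $d_0$ large, we get $\phi(U)\geq0.99$, and the restrictions to $B$ of the four measures $P$, $P'$, $P(\cdot\mid\zeta)$ and $P'(\cdot\mid\zeta)$ are within total variation distance $0.01$ of that of $\phi$. By Markov's inequality, there is a configuration $\upsilon\in U$ on $B$ at which all four densities with respect to $\phi$ lie in $[1/2,3/2]$. Since $P(\zeta)=P(\zeta\mid\upsilon)P(\upsilon)/P(\upsilon\mid\zeta)$, and likewise for $P'$,
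\begin{equation}\label{bayes}
\frac{P(\zeta)}{P'(\zeta)}\leq9\,\frac{P(\zeta\mid\upsilon)}{P'(\zeta\mid\upsilon)}.
\end{equation}

Call a cluster of $\upsilon$, possibly a single vertex, \emph{shared} if it contains an endpoint $a$ of an edge of $E_r\setminus B$ and an endpoint of an edge of $E\setminus(E_r\cup B)$. A shared cluster has a vertex $x$ within distance $\rho+1$ of some $z\in R_r$. The points $z$ that are not wide account for a bounded number of such clusters.

If $z$ is wide, every edge with an endpoint in $\La_{4n(z)}(z)$ belongs to $B$. Hence $a\notin\La_{4n(z)}(z)$ and $x\in\A_{n(z)}(z)$. By \eqref{chain}, the sets $\A_{n(z)}(z)$ along an arc of consecutive wide points lie in one cluster of $\upsilon$. The number of such arcs is bounded. So there are at most $q=q(K)$ shared clusters.

Now condition on $\upsilon$ and on all the edges of $H\setminus(E_r\cup B)$. The law on $E_r\setminus B$ is a random-cluster measure in which the clusters of $\upsilon$ are contracted. The outer edges and the boundary condition only make further identifications among shared clusters. These change any probability by a factor between $2^{-q}$ and $2^q$. Hence the right-hand side of \eqref{bayes} is at most $9\cdot4^q$.
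\end{proof}

We next show that the interfaces have linear total length, whatever the exterior datum. This plays the role of the bound on the energy of minimizers in \cite{Buc20}. We locate the interfaces by a coarse graining of the kind introduced in \cite{Pis96}.

Call $z\in k\Z^2$ \emph{good} if $U_k(z)$ occurs, and \emph{bad} otherwise. Sites congruent modulo $13k$ have disjoint boxes $\La_{6k}(z)$. By Theorem \ref{mixing} b) and the Markov property, we can fix an integer $k\geq\rho$ such that
\begin{equation}\label{bad}
\phi^1_H(\text{all sites of $S$ are bad})\leq(64e)^{-|S|}
\end{equation}
whenever $E_{6k}(z)\subset H$ for all $z\in S$.

Let $N$ be a large multiple of $k$, let $\eta$ be arbitrary, and set
\[
H:=E_{10N},\qquad Q:=\phi_H^1(\cdot\mid D_\eta),\qquad\mathbb L:=k\Z^2\cap\La_{10N}.
\]
All constants below are independent of $N$ and $\eta$. Consider the connected set of sites
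\[
\Sigma_0:=\big\{z\in\mathbb L:\ |z|>10N-6k,\ \text{ or }\ |z|=3N,\ \text{ or }\ z\in[0,10N]\times\{0\}\big\}.
\]
Let $\Sigma=\Sigma(\omega)$ be the connected component of $\Sigma_0$ in the union of $\Sigma_0$ with the bad sites of $\mathbb L\setminus\Sigma_0$. Put
\[
X:=E_{4N}\cup\bigcup_{z\in\Sigma}\big(H\cap E_{7k}(z)\big).
\]

The set $\Sigma$ is found by a deterministic \emph{exploration} that reads exactly the edges of $X$. First read $E_{4N}$. Then, starting from $\Sigma_0$, read $H\cap E_{7k}(z)$ for each site $z$ already found, and add its bad neighbours. Consequently, the cylinders
\[
\C=\{\omega':\ \omega'=\omega\text{ on }X(\omega)\}
\]
form a partition of $\{0,1\}^H$. We call them \emph{classes}. A class determines $\Sigma$, $X$, and the configuration $\zeta:=\omega|_X$.

\begin{thm}\label{linear}
There is $C_1$ such that $Q(|\Sigma|>C_1N)\leq e^{-N}$.
\end{thm}

\begin{proof}
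At most $64^m$ connected sets of $m$ sites contain the origin. Since $|\Sigma_0|\leq CN$, estimate \eqref{bad} gives
\[
\phi_H^1(|\Sigma|=m)\leq64^m(64e)^{-(m-|\Sigma_0|)}\leq e^{CN-m}.
\]
Closing all the edges that touch $\partial H$ shows that $\phi_H^1(D_\eta)\geq e^{-CN}$. We divide by this probability and sum over $m>C_1N$.
\end{proof}

A class is \emph{regular} if it meets $D_\eta$ and $|\Sigma|\leq C_1N$. A cluster of $\zeta\cap E_{4N}$ with a vertex in $\La_N$ is \emph{long} if it leaves $\La_{4N-\rho}$, and \emph{short} otherwise. The \emph{cut} of a function $\chi\colon V_H\to\{-1,1\}$ is the set of edges of $H$ at whose endpoints $\chi$ takes different values.

\begin{lem}\label{cut}
Let $\C$ be a regular class.

\emph{a)} There is $\chi\colon V_H\to\{-1,1\}$, equal to $\eta$ on $\partial H$, whose cut is contained in $X$ and is closed in $\zeta$. In particular, $\C\subset D_\eta$.

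\emph{b)} There are at most $C_2$ long clusters.
\end{lem}

\begin{proof}
Fix $\omega\in\C\cap D_\eta$. The \emph{tile} of a site $z$ is $z+[-k/2,k/2)^2$. The endpoints of an edge lie in equal or adjacent tiles.

Let $W$ be a component of $\mathbb L\setminus\Sigma$, let $[W]$ be the union of its tiles, and let $\partial W$ be the set of its sites adjacent to $\Sigma$. All sites of $\partial W$ are good, and $\partial W$ is connected by Proposition \ref{timar}. By \eqref{chain}, the sets $\A_k(z)$, $z\in\partial W$, lie in a single cluster $G_W$ of $\omega\cap\bigcup_{z\in\partial W}E_{6k}(z)$.

a) Let $\chi_W:=1$ if $G_W$ is connected in $\omega$ to a vertex of $\partial H$ with $\eta=1$, and $\chi_W:=-1$ otherwise. On each cluster of $\omega$ whose vertices all lie in a single $[W]$, put $\chi:=\chi_W$. On every other cluster, put $\chi:=1$ if it contains a vertex of $\partial H$ with $\eta=1$, and $\chi:=-1$ otherwise.

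The function $\chi$ is constant on clusters, so its cut is closed. Since $\partial H$ is covered by the tiles of $\Sigma_0$ and $\omega\in D_\eta$, we have $\chi=\eta$ on $\partial H$.

Let $x$ be a vertex with $\dist(x,\Sigma)>5k$. Then $x\in[W]$ for some $W$, and we claim that $\chi(x)=\chi_W$. This is clear if the cluster of $x$ stays in $[W]$. Otherwise, follow an open path from $x$ until it first leaves $[W]$. The preceding vertex lies in the tile of some $z\in\partial W$. As $|x-z|>4k$, that vertex belongs to $\A_k(z)$. So $x$ is connected to $G_W$, and the claim follows.

Consequently, every edge of the cut has an endpoint within distance $5k$ of $\Sigma$, and therefore belongs to $X$.

b) Among the $N/k$ rings $\{z\in\mathbb L:|z|=t\}$ with $t\in k\Z\cap(N,2N]$, one contains at most $C_1k$ sites of $\Sigma$. It contains at least one such site, so it meets at most $C_1k$ components $W$. These components lie in $\{|z|<3N\}$, so their clusters $G_W$ use only edges of $E_{4N}$.

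A long cluster has a vertex in a tile of this ring. The tiles of $\Sigma$ account for a bounded number of clusters. If the tile belongs to a component $W$, follow the cluster outwards until it first leaves $[W]$. As above, it meets $\A_k(z)$ for some $z\in\partial W$, so it contains $G_W$. Thus each $W$ accounts for at most one long cluster.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\beta<\beta_c$ we use Proposition \ref{compare} a). Let $\beta>\beta_c$, keep the notation of Section \ref{sec:energy}, and let $h$ be $(k,0)$ or $(0,k)$. The proof has five steps.

\medskip\noindent\textbf{Step 1. Choice of the square.}
For a regular class, put $d(z):=\dist(z,X\cup(E\setminus H))$. If $5N\leq|z|\leq6N$, then
\[
(1+d(z))^{-3}\leq N^{-3}+\sum_{e\in X\setminus E_{4N}}(1+\dist(z,e))^{-3}.
\]
Since $|X\setminus E_{4N}|\leq C|\Sigma|\leq CN$, we get
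\begin{equation}\label{average}
\sum_{r=5N}^{6N}\ \sum_{z\in R_r}(1+d(z))^{-3}\leq CN.
\end{equation}
For a suitable constant $K$, at least half of these radii therefore satisfy
\begin{equation}\label{admissible}
\sum_{z\in R_r}(1+d(z))^{-3}\leq K.
\end{equation}
This is where dimension two is decisive: the size of the interfaces is comparable to the number of available radii.

By Theorem \ref{linear} and Fubini's theorem, we can fix one radius $r\in[5N,6N]$ such that the family $\mathfrak F$ of regular classes satisfying \eqref{admissible} has
\begin{equation}\label{mass}
\sum_{\C\in\mathfrak F}Q(\C)\geq\frac14 .
\end{equation}
For $\C\in\mathfrak F$, let $X_0$ be the set of edges of $X$ within distance $5k$ of $\partial\La_r$. Each of them is within distance $6k$ of a point $z\in R_r$, which then has $d(z)\leq6k$. So \eqref{admissible} gives $|X_0|\leq C_3$ for some integer constant $C_3$.

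\medskip\noindent\textbf{Step 2. The translated competitor.}
Fix $\C\in\mathfrak F$, with its data $X$ and $\zeta$, and choose $\chi$ as in Lemma \ref{cut}. Set
\[
I:=X\cap E_{r-2k},\qquad O:=X\setminus E_{r+k}.
\]
Then $E_{4N}\subset I$ and $X\subset I\cup O\cup X_0$. We translate $\chi$ inside the square and keep it outside:
\[
\chi'(x):=\begin{cases}\chi(x-h)&\text{if }x\in\La_r,\\ \chi(x)&\text{if }x\notin\La_r.\end{cases}
\]
Let $F$ be the set of edges in the cut of $\chi'$ that belong neither to $I+h$ nor to $O$.

We claim that $|F|\leq C$. Let $e=\{x,y\}\in F$.
\begin{itemize}
\item If both endpoints are outside $\La_r$, then $e$ is in the cut of $\chi$ but not in $I\cup O$. So $e\in X_0$.
\item If both endpoints are in $\La_r$, the same argument gives $e-h\in X_0$.
\item If $x\in\La_r$ and $y\notin\La_r$, then $\chi(x-h)\neq\chi(y)$. There is a path from $x-h$ to $y$ within distance $2k$ of $x$. It contains an edge of the cut of $\chi$, and this edge belongs to $X_0$.
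\end{itemize}
In every case $e$ is within distance $2k$ of $X_0$, which proves the claim.

Define the event
\[
\C':=\big\{\omega:\ \omega_e=\zeta_e\text{ for }e\in O,\quad\omega_{e+h}=\zeta_e\text{ for }e\in I,\quad\omega_e=0\text{ for }e\in F\big\}.
\]
The three sets of prescribed edges are disjoint. On $\C'$ the whole cut of $\chi'$ is closed. Indeed, its edges in $O$ belong to the cut of $\chi$, and its edges in $I+h$ are translates of edges of that cut. Since $\chi'=\eta$ on $\partial H$, we have $\C'\subset D_\eta$.

\medskip\noindent\textbf{Step 3. The cost is bounded.}
Conditionally on $\omega=\zeta$ on $O$, the measure $\phi^1_H$ becomes $\phi^\xi_{H\setminus O}$ for some $\xi$. By \eqref{admissible}, Lemma \ref{ratio} applies in $H\setminus O$ to both $I$ and $I+h$, with constant $(1+k)^3K$. Since $\phi$ is periodic, it gives
\[
\phi^\xi_{H\setminus O}\big(\omega_{e+h}=\zeta_e\text{ for }e\in I\big)\geq c\,\phi^\xi_{H\setminus O}\big(\omega_e=\zeta_e\text{ for }e\in I\big).
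\]
By finite energy, closing the edges of $F$ costs a bounded factor. Hence $\phi_H^1(\C')\geq c\,\phi_H^1(\C)$. Both events are contained in $D_\eta$, so
\begin{equation}\label{cost}
Q(\C')\geq c\,Q(\C).
\end{equation}

The competitors also have bounded overlap:
\begin{equation}\label{overlap}
\sum_{\C\in\mathfrak F}\one_{\C'}\leq2^{C_3}.
\end{equation}
To see this, take a configuration $\omega$ and a string of $C_3$ bits. Run the exploration of Section \ref{sec:energy} with the following answers. When it first asks for an edge $e$, answer $\omega_{e+h}$ if $e\in E_{r-2k}$, answer $\omega_e$ if $e\notin E_{r+k}$, and otherwise use the next bit of the string. If $\omega\in\C'$, then for one of the strings this reproduces the exploration of $\C$, because $|X_0|\leq C_3$. So $\omega$ and the string determine $\C$, which proves \eqref{overlap}.

\medskip\noindent\textbf{Step 4. Periodicity.}
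For $\C\in\mathfrak F$, let $\nu_\C$ be the following law on the spins in $\La_N$: long clusters receive the sign $\chi$, and short clusters receive independent uniform signs.

Let $\omega\in\C$. The short clusters are clusters of $\omega$ that do not meet $\partial H$. The long ones lie in at most $C_2$ other clusters of $\omega$. The function $\chi$ is constant on each of these and agrees with $\eta$ on $\partial H$. So in the Edwards--Sokal coupling they all receive the sign $\chi$ with probability at least $2^{-C_2}$. Therefore, given $\omega$, the law of $(\sigma_x)_{x\in\La_N}$ is bounded below, as a measure, by $2^{-C_2}\nu_\C$.

If $\omega\in\C'$, the same argument with $\chi'$ gives the same lower bound for the conditional law of $(\sigma_{x+h})_{x\in\La_N}$.

We integrate with respect to $Q$ and use \eqref{cost} and \eqref{overlap}. Under $\mu_H^\eta$, the laws of $(\sigma_x)_{x\in\La_N}$ and of $(\sigma_{x+h})_{x\in\La_N}$ are then both bounded below by
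\[
c\sum_{\C\in\mathfrak F}Q(\C)\,\nu_\C .
\]
By \eqref{mass}, their total variation distance is at most $1-c/4$, uniformly in $N$ and $\eta$. Averaging over $\eta$, the same is true under any Gibbs state $\mu$.

If $\mu$ is extremal, so is its translate by $h$, and Proposition \ref{compare} b) shows that they coincide. By the extremal decomposition, every Gibbs state is invariant under $k\Z^2$.

\medskip\noindent\textbf{Step 5. Identification of the states.}
This last step follows the idea of \cite{Leb77}. A regular class is contained in $D_\eta$, so $Q(\cdot\mid\C)=\phi_H^1(\cdot\mid\C)$. We apply Theorem \ref{mixing} a) in $H\setminus X$, sum as in \eqref{average}, and use Theorem \ref{linear} for the remaining classes. This gives
\[
\sum_{e\in E_{6N}\setminus E_{5N}}|Q(\omega_e)-\phi(\omega_e)|\leq CN+CN^2e^{-N}.
\]
By \eqref{ES} and averaging over $\eta$, every Gibbs state $\mu$ satisfies
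\[
\sum_{e\in E_{6N}\setminus E_{5N}}|\mu(\sigma_e)-\mu^+(\sigma_e)|\leq CN.
\]
Each $k\Z^2$-orbit of edges contributes at least $cN^2$ equal terms. Hence $\mu(\sigma_e)=\mu^+(\sigma_e)$ for all $e\in E$.

Let $A\subset V$ be finite, let $e\in E$, and put $B:=A\triangle e$, so that $\sigma_A\sigma_B=\sigma_e$. Apply Proposition \ref{ginibre} to $\mu_\La^+$ and $\mu_\La^\eta$, average over $\eta$, and let $\La\uparrow V$. We find
\[
\big|\mu^+(\sigma_A)\mu(\sigma_B)-\mu^+(\sigma_B)\mu(\sigma_A)\big|\leq\mu^+(\sigma_e)-\mu(\sigma_e)=0.
\]
By the Griffiths inequalities $\mu^+(\sigma_A)>0$. So the ratio $\mu(\sigma_A)/\mu^+(\sigma_A)$ does not change when $A$ is replaced by $A\triangle e$. By \eqref{conn}, it depends only on the parity of $|A|$. It equals $1$ for even sets and some $\lambda\in[-1,1]$ for odd sets. Thus
\[
\mu=\frac{1+\lambda}2\,\mu^++\frac{1-\lambda}2\,\mu^-.\qedhere
\]
\end{proof}

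\section{Some examples}\label{sec:ex}

We spell out the result for the two standard families of non-planar two-dimensional ferromagnets.

\begin{example}
Let $V=\Z^2$ and $J_{xy}=J(x-y)$, where $J\geq0$ is even and has a finite support that generates $\Z^2$. Assumptions \eqref{ferro} to \eqref{conn} are immediate. This family includes the model with nearest and next-nearest neighbour couplings, and the Kac models of any finite range.

\begin{cor}
For every $\beta>\beta_c$, an irreducible translation-invariant Ising ferromagnet of finite range on $\Z^2$ has exactly two extremal Gibbs states.
\end{cor}
\end{example}

\begin{example}
Let $G$ be a finite connected graph, and consider the nearest-neighbour model on $\Z^2\times G$. Choose distinct points $a_g\in[0,1)^2$ for the vertices $g$ of $G$, and place $(z,g)$ at $z+a_g$. Then \eqref{ferro} to \eqref{conn} hold. Taking for $G$ a box, we obtain the following.

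\begin{cor}
Let $d\geq3$ and $L\geq0$. At every non-critical temperature, all Gibbs states of the Ising model on the slab $\Z^2\times\{0,\dots,L\}^{d-2}$ are convex combinations of $\mu^+$ and $\mu^-$.
\end{cor}

So the interface states found by Dobrushin \cite{Dob72} on $\Z^3$ have no counterpart on a slab, however thick, at any temperature below its critical one.
\end{example}

\appendix
\section{Some known results}

\begin{prop}[Ginibre \cite{Gin70}, Lebowitz \cite{Leb77}]\label{ginibre}
On a finite set of spins, let $\av\cdot$ and $\av\cdot'$ have weights $\exp\sum_SK_S\sigma_S$ and $\exp\sum_SK'_S\sigma_S$, where $|K'_S|\leq K_S$. Then, for all sets $A,B$ and $\theta=\pm1$,
\[
\av{\sigma_A\sigma_B}-\theta\av{\sigma_A\sigma_B}'\geq\big|\av{\sigma_A}\av{\sigma_B}'-\theta\av{\sigma_B}\av{\sigma_A}'\big|.
\]
\end{prop}

\begin{proof}
In the product measure, write $\sigma'=\tau\sigma$. For fixed $\tau$ the couplings $K_S+K'_S\tau_S$ are non-negative. By the first Griffiths inequality, for $t=\pm1$ the function
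\[
(\sigma_A-t\theta\sigma'_A)(\sigma_B+t\sigma'_B)=\sigma_A\sigma_B(1-t\theta\tau_A)(1+t\tau_B)
\]
has non-negative expectation. Expanding gives the claim.
\end{proof}

\begin{prop}[Burton and Keane \cite{BK89}]\label{BK}
Let $\nu$ be a $\Z^2$-invariant probability measure on $\{0,1\}^E$. Suppose that the conditional probability that an edge is open, given all the others, is bounded away from $0$ and $1$. Then $\nu$-almost surely there is at most one infinite cluster.
\end{prop}

\noindent The original statement is on $\Z^d$. For amenable quasi-transitive graphs, where the proof is the same, see \cite{HJ06}.

\begin{prop}[Holley's criterion, see {\cite[Chapter 2]{Gri06}}]\label{holley}
Let $P,P'$ be strictly positive probability measures on $\{0,1\}^S$, with $S$ finite. Suppose that $P(\omega_i=1\mid\zeta)\leq P'(\omega_i=1\mid\zeta')$ for every $i\in S$ and all $\zeta\leq\zeta'$ on $S\setminus\{i\}$. Then $P\preceq P'$.
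\end{prop}

\begin{prop}[A Peierls estimate]\label{peierls}
There is an absolute constant $\delta_0>0$ with the following property. Fix $\lambda>1$. Suppose that some sites of $\{z\in\Z^2:t\leq|z|\leq\lambda t\}$ are removed at random, and that each set $S$ is entirely removed with probability at most $\delta_0^{|S|}$. Then, with probability at least $1-Ce^{-ct}$, the remaining sites contain a path crossing the annulus and $ct$ disjoint closed paths surrounding the origin. Here $c$ and $C$ depend only on $\lambda$.
\end{prop}

\begin{proof}
If there is no crossing, planar duality gives a closed path of at least $t$ removed sites. Counting paths shows that this has probability at most $Ce^{-ct}$.

Let $w$ be the width of the annulus. Outside an event of probability at most $Ct\,16^w\delta_0^{w/2}$, every path crossing the annulus contains at least $w/2$ remaining sites. Let $T(z)$ be the least number of remaining sites on a path from the inner boundary to $z$. For each integer $1\leq j\leq w/2$, the remaining sites with $T=j$ meet every crossing. By duality, they contain a closed path surrounding the origin.
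\end{proof}

\begin{prop}[Boundary connectivity, see \cite{Tim13}]\label{timar}
Let $\mathbb L$ be a box of sites with the eight-neighbour adjacency, let $\Sigma\subset\mathbb L$ be connected, and let $W$ be a component of $\mathbb L\setminus\Sigma$. Then the set $\partial W$ of sites of $W$ adjacent to $\Sigma$ is connected.
\end{prop}

\begin{proof}
Suppose that $\partial W$ splits into non-empty parts $B_1,B_2$ with no adjacency between them. Join $B_1$ to $B_2$ inside $W$ and return through $\Sigma$. This gives a cycle with exactly one step between $B_1$ and $\Sigma$. On the other hand, every triangle has an even number of such steps, and triangles generate the cycle space of $\mathbb L$ modulo $2$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aiz80} M. Aizenman. Translation invariance and instability of phase coexistence in the two-dimensional Ising system. \emph{Comm. Math. Phys.}, 73:83--94, 1980.

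\bibitem{Aiz82} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.}, 86:1--48, 1982.

\bibitem{Ale98} K. S. Alexander. On weak mixing in lattice models. \emph{Probab. Theory Related Fields}, 110:441--471, 1998.

\bibitem{BT17} I. Benjamini and V. Tassion. Homogenization via sprinkling. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 53, 2017.

\bibitem{Bod05} T. Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields}, 132:83--118, 2005.

\bibitem{Bod06} T. Bodineau. Translation invariant Gibbs states for the Ising model. \emph{Probab. Theory Related Fields}, 135:153--168, 2006.

\bibitem{BLP79} J. Bricmont, J. L. Lebowitz, and C.-E. Pfister. On the equivalence of boundary conditions. \emph{J. Stat. Phys.}, 21:573--582, 1979.

\bibitem{Buc20} C. Bucur. A symmetry result in $\R^2$ for global minimizers of a general type of nonlocal energy. \emph{Calc. Var. Partial Differential Equations}, 59, 2020. First posted on arXiv in August 2017.

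\bibitem{BV16} C. Bucur and E. Valdinoci. \emph{Nonlocal diffusion and applications}. Springer, 2016.

\bibitem{BK89} R. M. Burton and M. Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.}, 121:501--505, 1989.

\bibitem{CDIV14} L. Coquille, H. Duminil-Copin, D. Ioffe, and Y. Velenik. On the Gibbs states of the noncritical Potts model on $\Z^2$. \emph{Probab. Theory Related Fields}, 158:477--512, 2014.

\bibitem{CELR18} L. Coquille, A. C. D. van Enter, A. Le Ny, and W. M. Ruszel. Absence of Dobrushin states for $2d$ long-range Ising models. \emph{J. Stat. Phys.}, 172, 2018.

\bibitem{CV12} L. Coquille and Y. Velenik. A finite-volume version of Aizenman--Higuchi theorem for the 2d Ising model. \emph{Probab. Theory Related Fields}, 153:25--44, 2012.

\bibitem{Dob72} R. L. Dobrushin. Gibbs state describing coexistence of phases for a three-dimensional Ising model. \emph{Theory Probab. Appl.}, 17:582--600, 1972.

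\bibitem{DS85} R. L. Dobrushin and S. B. Shlosman. The problem of translation invariance of Gibbs states at low temperatures. \emph{Soviet Sci. Rev. Sect. C}, 5:53--195, 1985.

\bibitem{DGR20} H. Duminil-Copin, S. Goswami, and A. Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.}, 374:891--921, 2020.

\bibitem{FV17} S. Friedli and Y. Velenik. \emph{Statistical mechanics of lattice systems}. Cambridge University Press, 2017.

\bibitem{FP81} J. Fr\"ohlich and C.-E. Pfister. On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems. \emph{Comm. Math. Phys.}, 81:277--298, 1981.

\bibitem{Geo11} H.-O. Georgii. \emph{Gibbs measures and phase transitions}. De Gruyter, second edition, 2011.

\bibitem{GH00} H.-O. Georgii and Y. Higuchi. Percolation and number of phases in the two-dimensional Ising model. \emph{J. Math. Phys.}, 41:1153--1169, 2000.

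\bibitem{Gin70} J. Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.}, 16:310--328, 1970.

\bibitem{GM23} A. Glazman and I. Manolescu. Structure of Gibbs measures for planar FK-percolation and Potts models. \emph{Probab. Math. Phys.}, 4, 2023.

\bibitem{Gri06} G. Grimmett. \emph{The random-cluster model}. Springer, 2006.

\bibitem{GKPPS26} T. S. Gunaratnam, D. Krachun, C. Panagiotis, R. Panis, and F. Severo. Supercritical sharpness for the random cluster representation of real-valued spin models. arXiv:2608.18045, 2026.

\bibitem{GPPS26} T. S. Gunaratnam, C. Panagiotis, R. Panis, and F. Severo. Supercritical sharpness for Ising double random currents. arXiv:2610.20583, 2026.

\bibitem{HJ06} O. H\"aggstr\"om and J. Jonasson. Uniqueness and non-uniqueness in percolation theory. \emph{Probab. Surv.}, 3:289--344, 2006.

\bibitem{Hig81} Y. Higuchi. On the absence of non-translation invariant Gibbs states for the two-dimensional Ising model. In \emph{Random fields (Esztergom, 1979)}, pages 517--534. North-Holland, 1981.

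\bibitem{Leb77} J. L. Lebowitz. Coexistence of phases in Ising ferromagnets. \emph{J. Stat. Phys.}, 16:463--476, 1977.

\bibitem{LP81} J. L. Lebowitz and C.-E. Pfister. Surface tension and phase coexistence. \emph{Phys. Rev. Lett.}, 46:1031--1033, 1981.

\bibitem{Pis96} A. Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields}, 104:427--466, 1996.

\bibitem{Rao20} A. Raoufi. Translation-invariant Gibbs states of the Ising model: general setting. \emph{Ann. Probab.}, 48:760--777, 2020.

\bibitem{Ric07} T. Richthammer. Translation-invariance of two-dimensional Gibbsian point processes. \emph{Comm. Math. Phys.}, 274:81--122, 2007.

\bibitem{Rus79} L. Russo. The infinite cluster method in the two-dimensional Ising model. \emph{Comm. Math. Phys.}, 67:251--266, 1979.

\bibitem{SV13} O. Savin and E. Valdinoci. Some monotonicity results for minimizers in the calculus of variations. \emph{J. Funct. Anal.}, 264:2469--2496, 2013.

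\bibitem{Sev24} F. Severo. Slab percolation for the Ising model revisited. arXiv:2312.06831, 2023.

\bibitem{Tim13} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.}, 141:475--480, 2013.

\end{thebibliography}
\end{document}
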